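# Anosov flows on infinite covers: orbit counting, local mixing and ergodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dougall and Sharp showed that the deck group of a cover of an Anosov flow is amenable exactly when closed orbits grow at the same exponential rate as on the maximal abelian subcover. We determine the size of the correction to this rate for every deck group: it lies between two powers of the return probability of simple random walk on the group. For virtually nilpotent groups we prove an exact prime orbit theorem and local mixing. We also classify the covers on which a lifted Gibbs measure is ergodic, which proves a conjecture of Jaerisch. No symmetry is assumed.

## 1. Introduction

Let $\phi$ be a smooth Anosov flow on a closed manifold $M$, and let $X\to M$ be a regular cover with infinite deck group $G$. As in [DS], **we assume throughout that the lifted flow $\phi_X$ is topologically transitive.**

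For a conjugacy class $\mathfrak c\subset G$, let $N(T;\mathfrak c)$ count the closed orbits of $\phi$, iterates included, with period at most $T$ and monodromy in $\mathfrak c$. Thus $N(T)=N(T;\{1\})$ counts the orbits that lift to closed orbits.

A *Gibbs state* $m$ is the equilibrium state of a Hölder function on $M$, and $\tilde m$ denotes its lift to $X$. An invariant measure is *centered* if its winding cycle vanishes on $\operatorname{Hom}(G,\mathbb R)\subset H^1(M,\mathbb R)$. Let $h$ be the largest entropy of a centered measure. It is attained by the equilibrium state $m_*$ of a class $\xi\in\operatorname{Hom}(G,\mathbb R)$, and it is the orbit growth rate of the maximal abelian subcover [Sh].

### Previous results

*General covers.* Dougall and Sharp [DS] proved that $\limsup T^{-1}\log N(T)=h$ if and only if $G$ is amenable. This leaves the subexponential factor undetermined.

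*Exact asymptotics.* For $G=\mathbb Z^d$ one has $N(T)\sim Ce^{hT}/T^{1+d/2}$ [PS, KS, Sh], and local mixing is known [OP, DNP]. Katsuda [K2] treats torsion-free nilpotent covers of constant curvature surfaces by the Selberg trace formula. He conjectures the analogue for Anosov flows in [K1], and leaves both that case and variable curvature open in [K2]. Gomez and Terhesiu [GT] study ratio limits for extensions of Gibbs–Markov maps, and extensions by dihedral-type groups. For independent increments, nilpotent local limit theorems are proved in [Al, BB].

*Ergodicity.* The abelian case goes back to Rees [Re]. Liouville measure in constant curvature is understood through Brownian motion, by work of Sullivan and Varopoulos. For general Hölder potentials, Jaerisch [Ja] proved that recurrence forces $G$ to be amenable. He conjectured that it forces $G$ to be virtually $\mathbb Z^d$ with $d\le2$, and proved this for potentials depending on one coordinate.

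### New results

Let $p(t)$ be the return probability of the continuous-time simple random walk on $G$, and put $I(t)=-\log p(t)$.

**Theorem A.** *For every $G$ there are $c,C>0$ such that, for all large $T$,*
$$e^{hT}p(T)^{C}\le N(T)\le e^{hT}p(T)^{c}.$$

By Kesten's criterion this contains the theorem of Dougall and Sharp. Known estimates for $p$ (see [Wo]) give, for example:

* $N(T)=\exp(hT-\Theta(T^{1/3}))$ if $G$ is polycyclic of exponential growth;
* $N(T)=\exp(hT-\Theta(T^{d/(d+2)}))$ if $G=(\mathbb Z/2)\wr\mathbb Z^d$;
* $e^{-hT}N(T)$ has a polynomial lower bound if and only if $G$ is virtually nilpotent.

In the last case we obtain exact asymptotics. Call $\phi_X$ *non-arithmetic* if its periods generate a dense subgroup of $\mathbb R$.

**Theorem B.** *Let $G$ be virtually nilpotent of growth degree $D$, and let $\phi_X$ be non-arithmetic. For every centered Gibbs state $m$ there is $\kappa(m)\in(0,\infty)$ such that*
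$$\lim_{T\to\infty}T^{D/2}\int A\cdot B\circ\phi_X^T\,d\tilde m=\kappa(m)\,\tilde m(A)\,\tilde m(B)\qquad(A,B\in C_c(X)).$$
*For every finite conjugacy class $\mathfrak c$,*
$$N(T;\mathfrak c)\sim|\mathfrak c|\,e^{-\xi(\mathfrak c)}\,\kappa(m_*)\,\frac{e^{hT}}{h\,T^{1+D/2}}.$$

Under our hypotheses on the lift, this is the asymptotic law conjectured in [K1], without the assumption made there that the measure of maximal entropy is centered. We express $\kappa$ through a hypoelliptic heat kernel. We do not compare it with the spectral zeta expression proposed in [K1].

**Theorem C.** *For a Gibbs state $m$ the following are equivalent:*

1. *$(\phi_X,\tilde m)$ is conservative;*
2. *$(\phi_X,\tilde m)$ is ergodic;*
3. *$m$ is centered and $G$ is virtually $\mathbb Z$ or $\mathbb Z^2$.*

Section 8 deduces Jaerisch's conjecture and classifies the normal subgroups of divergence type in cocompact negative curvature.

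Transitivity and non-arithmeticity hold for the geodesic flow on every regular cover of a closed negatively curved manifold, other than the universal cover [Eb, Da]. In particular, every infinite finitely generated group occurs in Theorem A.

The two main new tools are a lower bound for centered non-symmetric random walks on arbitrary groups (Proposition 3.1(b)) and an energy inequality for $\ell^2(G)$-valued transfer operators (Proposition 5.1). The second replaces Fourier analysis on $G$.

## 2. Preliminaries

Positive constants $c,C$ may change from line to line.

### 2.1. Return probabilities

Fix a finite symmetric generating set $S\not\ni1$, with word length $|\cdot|$. Put
$$\Delta v(g)=|S|^{-1}\sum_{s\in S}(v(gs)-v(g)),\qquad \mathcal E(v)=-\langle\Delta v,v\rangle,\qquad p_t=e^{t\Delta}\delta_1,$$
so that $p(t)=p_t(1)$. Write $\|\cdot\|$ for the $\ell^2(G)$ norm.

By the spectral theorem, $I$ is increasing and concave, $I(0)=0$, and $I(t)\le t$. Hence $I(ct)\asymp I(t)$. By Kesten's theorem, $I(t)=o(t)$ if $G$ is amenable, and $I(t)\ge ct$ otherwise. By Varopoulos's theorem, growth of degree at least $D$ implies $p(t)\le Ct^{-D/2}$. In particular $I(t)\ge c\log t$ for large $t$. See [Wo] for these facts.

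If $\|v\|_1\le1$, Jensen's inequality gives $\|v\|^2e^{-t\mathcal E(v)/\|v\|^2}\le\langle e^{t\Delta}v,v\rangle\le p(t)$. This yields Coulhon's form of the Nash inequality:
$$\mathcal E(v)\ge t^{-1}\|v\|^2\log\big(\|v\|^2/p(t)\big).\tag{2.1}$$
For growth of degree $D$, the choice $t=C\|v\|^{-4/D}$ gives
$$\mathcal E(v)\ge c\|v\|^{2+4/D}.\tag{2.2}$$
By inversion, the same inequalities hold with left differences.

### 2.2. Coding

We use the standard coding [Bo, PP], lifted to $X$ as in [DS, §§6–7].

There is a finite strongly connected directed graph with edge labels $\psi(e)\in G$. A *word* $w$ is a finite path, and its label $\psi(w)$ is the product of its edge labels. Let $\Sigma$ be the space of one-sided infinite paths, with shift $\sigma$ and metric $d(x,y)=\theta^{\min\{i\ge0:x_i\ne y_i\}}$, for a suitable $\theta\in(0,1)$. There is also a Lipschitz roof function $r:\Sigma\to(0,\infty)$.

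The flow $\phi_X$ is a proper, finite-to-one factor of the suspension under $r$ of the two-sided skew product $(x,g)\mapsto(\sigma x,g\psi(x_0))$. For lifted Gibbs states, the factor map is a measure isomorphism. Transitivity gives:

**(T)** Any two vertices are joined by a word with any prescribed label.

For a closed word put $\ell(w)=r^{|w|}(w^\infty)$, where superscripts denote Birkhoff sums. Since the coding is bounded-to-one, non-arithmeticity gives:

**(N)** The numbers $\ell(w)$, for $w$ closed with $\psi(w)=1$, generate a dense subgroup of $\mathbb R$.

A Gibbs state corresponds to a Gibbs measure $\mu$ on $\Sigma$ with a Lipschitz potential $f$, normalized by $\sum_e e^{f(ex)}=1$. It is centered exactly when $\mu(\alpha\circ\psi)=0$ for all $\alpha\in\operatorname{Hom}(G,\mathbb R)$. For admissible $wx$ write
$$\pi(w|x)=e^{f^{|w|}(wx)},\qquad r(w|x)=r^{|w|}(wx),\qquad\bar r=\mu(r).$$
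*Bounded distortion* says that $\log\pi(w|\cdot)$ and $r(w|\cdot)$ are Lipschitz uniformly in $w$. In particular $\pi(w|x)\asymp\mu[w]$.

Define $\beta(\alpha)$ by the pressure equation $P(\alpha\circ\psi-\beta(\alpha)r)=0$. The function $\beta$ is smooth and convex. It is also proper, because by (T) every $\alpha\ne0$ is positive on the label of some closed word. At a minimum point $\xi$ the associated Gibbs state $m_*$ is centered, and the variational principle gives $\beta(\xi)=h>0$. For this state and closed words $w$,
$$\mu[w]\asymp e^{f^{|w|}(w^\infty)}=e^{\xi(\psi(w))-h\ell(w)}.\tag{2.3}$$

The orbits on which the coding is not a period-preserving bijection have $e^{\xi}$-weighted growth rate below $h$ ([Bo]; see [DS, §6]). By (2.3), only $O(T^2e^{hT/2})$ proper powers have $\ell\le T$ and label in $\mathfrak c$. Hence, for some $h'<h$,
$$N(T;\mathfrak c)=\#\{\text{primitive closed }w:\ \psi(w)\in\mathfrak c,\ \ell(w)\le T\}/\text{rotation}+O(e^{h'T}).\tag{2.4}$$

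## 3. Centered random walks

A measure $\nu$ on $G$ is *centered* if $\sum_a\nu(a)\alpha(a)=0$ for all $\alpha\in\operatorname{Hom}(G,\mathbb R)$.

**Proposition 3.1.** *Let $\nu$ be a probability measure that is positive on $S\cup\{1\}$.*

*(a) For all $n$, we have $\nu^{*n}(1)\le e^{-cI(n)}$.*

*(b) If $\nu$ is centered and has a finite third moment, then for all $t>0$,*
$$\sum_ne^{-t}\frac{t^n}{n!}\nu^{*n}(1)\ge e^{-CI(t)}.$$

For symmetric measures, a comparison theorem is due to Pittet and Saloff-Coste [PSC]. Part (a) is a standard Nash argument.

*Proof of (a).* The variance identity gives $\|v\|^2-\|v*\nu\|^2\ge c\mathcal E(v)$. Put $x_k=\|\nu^{*k}\|^2$. Either $x_n\le p(n)^{1/2}$, or (2.1) with $t=n$ gives $x_{k+1}\le(1-cI(n)/n)x_k$ for all $k<n$. In both cases $\nu^{*n}(1)^2\le x_n\le e^{-cI(n)}$. ∎

Part (b) needs two lemmas. The first bounds a Donsker–Varadhan functional. It uses cycle decompositions, in the spirit of [Ma].

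**Lemma 3.2.** *Let $\nu$ be a finite centered measure, positive on $S$, with a finite third moment. If $u>0$ has bounded logarithm and $0<\varphi\in\ell^2(G)$, then*
$$\sum_{g,a}\varphi(g)^2\nu(a)\Big(\frac{u(ga)}{u(g)}-1\Big)\ge-C\mathcal E(\varphi),$$
*where $C$ depends only on $\nu$ and $S$.*

*Proof.* We may assume $\nu(1)=0$. Put $m=\varphi^2$.

*Step 1: cycles.* A *relation* is a sequence $(a_1,\dots,a_k)$ of nontrivial elements with product $1$. Its counting measure is $\sum\delta_{a_i}$ and its length is $\sum|a_i|$. We claim that, for some $K\ge0$,
$$\nu^+:=\nu+K1_S=\sum_jc_jn_j,\qquad c_j\ge0,\qquad\sum_jc_jL_j^3<\infty,\tag{3.1}$$
where $n_j$ is the counting measure of a relation of length $L_j$.

Spell each $a$ geodesically as $s_1\cdots s_k$, and give the relation $(a,s_k^{-1},\dots,s_1^{-1})$ the weight $\nu(a)$. These relations sum to $\nu+\check\zeta$. Here $\zeta=\sum_a\nu(a)\sum_i\delta_{s_i}$ is a centered measure on $S$, and $\check\zeta(s)=\zeta(s^{-1})$.

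The centered measures on $S$ form a rational polyhedral cone. So $\zeta$ is a finite nonnegative combination of integer-valued centered measures. For each of these, the product of its letters is torsion in $G^{\rm ab}$, so some power of it is inverted by a product of commutators. A product of commutators can be spelled using each $s$ as often as $s^{-1}$. Therefore $\zeta$ plus some symmetric measure on $S$ is a finite combination of relations.

Adding the two families represents $\nu$ plus a symmetric measure on $S$. Adding relations $(s,s^{-1})$ makes that symmetric measure constant. This proves (3.1).

*Step 2: a circulation.* Regard $(g,a)$ as an edge from $g$ to $ga$. Each relation traces a cycle. Around each left translate $Z$ of the $j$th cycle, send the flow $c_j\min_Zm$. The total flow $J_0$ is divergence-free, and
$$R(g,a):=m(g)\nu^+(a)-J_0(g,a)\ge0.$$
The number $R(g,a)$ is a sum of terms $c_j(m(g)-\min_Zm)$ whose weights $c_j$ total $\nu^+(a)$. Also $m(g)-\min_Zm\le2\varphi(g)\operatorname{osc}_Z\varphi$. Spelling the $j$th cycle in generators shows that the sum of $(\operatorname{osc}_Z\varphi)^2$ over its translates is at most $CL_j^2\mathcal E(\varphi)$. By Cauchy–Schwarz,
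$$\sum_{g,a}\frac{R(g,a)^2}{m(g)\nu^+(a)}\le C\sum_jc_jL_j^3\,\mathcal E(\varphi)\le C\mathcal E(\varphi).\tag{3.2}$$

*Step 3: removing $K$.* For $s\in S$ put
$$b(g,s)=\min\{Km(g),\,Km(gs),\,J_0(g,s),\,J_0(gs,s^{-1})\},$$
and put $b=0$ on the other edges. Since $b$ is invariant under edge reversal, $J=J_0-b$ is nonnegative, summable and divergence-free.

For $a\notin S$ we have $J-m\nu=-R$. For $s\in S$ we have $J-m\nu=(Km(g)-b)-R$, where
$$0\le Km(g)-b(g,s)\le K|m(g)-m(gs)|+R(g,s)+R(gs,s^{-1}).$$
Use this bound when $m(gs)\le4m(g)$. When $m(gs)>4m(g)$, use instead
$$(Km(g)-b)^2/m(g)\le K^2m(g)\le K^2(\varphi(gs)-\varphi(g))^2.$$
Together with (3.2), these give $\sum(J-m\nu)^2/(m\nu)\le C\mathcal E(\varphi)$.

*Step 4.* For $w>0$, $J\ge0$ and real $z$,
$$w(e^z-1)-Jz\ge J-w-J\log(J/w)\ge-(J-w)^2/w.$$
Take $w=m(g)\nu(a)$ and $z=\log u(ga)-\log u(g)$, and sum over edges. The sum of the terms $Jz$ vanishes because $J$ is divergence-free. ∎

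**Lemma 3.3.** *The marginals $m_\tau=p_\tau p_{t-\tau}/p(t)$ of the simple random walk bridge satisfy*
$$\int_0^t\mathcal E(\sqrt{m_\tau})\,d\tau\le2I(t).$$

*Proof.* Put $A=p_\tau$ and $B=p_{t-\tau}+\eta$, with $\eta>0$. Differentiating and summing by parts gives
$$\frac d{d\tau}\sum_gAB\log B=\frac1{|S|}\sum_{g,s}A(g)\Big(B(gs)\log\frac{B(gs)}{B(g)}-B(gs)+B(g)\Big).$$
The bracket is at least $(\sqrt{B(gs)}-\sqrt{B(g)})^2$. Integrate over $[0,t]$ and let $\eta\to0$. By Fatou's lemma,
$$\int_0^t\frac1{|S|}\sum_{g,s}p_\tau(g)\Big(\sqrt{p_{t-\tau}(gs)}-\sqrt{p_{t-\tau}(g)}\Big)^2d\tau\le p(t)I(t).$$
The same bound holds with $\tau$ and $t-\tau$ exchanged. The product rule for differences of $\sqrt{p_\tau}\sqrt{p_{t-\tau}}$ finishes the proof. ∎

*Proof of Proposition 3.1(b).* Write $\nu=\nu'+b|S|^{-1}1_S$, with $0<b<1$ and $\nu'$ positive on $S$. Then $\nu'$ is centered. Let $\mathcal L$ be the generator of the continuous-time $\nu$-walk, and put $u_t=e^{t\mathcal L}(\delta_1+\eta)$. Then
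$$\partial_tu_t=b\Delta u_t+V_tu_t,\qquad V_t(g)=\sum_a\nu'(a)\Big(\frac{u_t(ga)}{u_t(g)}-1\Big),$$
and $V$ is bounded.

Apply the Feynman–Kac formula for the simple random walk of rate $b$, keep only the paths that return to $1$, and use Jensen's inequality. With $m_\tau$ denoting the bridge marginals of duration $bt$, we obtain
$$u_t(1)\ge p(bt)\exp\int_0^t\sum_gm_{b\tau}(g)V_{t-\tau}(g)\,d\tau.$$
By Lemmas 3.2 and 3.3, the right side is at least $e^{-CI(t)}$, with $C$ independent of $\eta$. Let $\eta\to0$. ∎

## 4. Proof of Theorem A

### 4.1. Regeneration

Fix a vertex $o$. For a vertex $a$, let $\Sigma_a$ be the set of paths starting at $a$, and put $\mu_a=\mu(\cdot\,|\,\Sigma_a)$. The next lemma is a version of the regeneration constructions of Lalley [L1] and Berbee.

**Lemma 4.1.** *For any Gibbs measure $\mu$, a path with law $\mu_o$ can be realized as a concatenation of i.i.d. closed words $W_1,W_2,\dots$ based at $o$. The length $|W_1|$ has an exponential tail, and every nonempty closed word $w$ at $o$ has positive probability. For some $\varepsilon>0$ and all such $w$,*
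$$\sum_{k\ge1}\mathbb P(W_1\cdots W_k=w)=\varepsilon\mu_o[w].\tag{4.1}$$

*Proof.* Reveal the path edge by edge. Suppose the unread part has conditional law $q\mu_a$, with $\operatorname{Lip}(\log q)\le B$. After an edge $e$ is read, the new density is proportional to $q(ex)e^{f(ex)}$. Its logarithm has Lipschitz constant at most $B'=\theta(B+\operatorname{Lip}f)$. Fix $B$ so large that $B'<B$.

On arrival at $o$, the density $q$ is at least $e^{-B'}$. Write $q=\varepsilon+(1-\varepsilon)q'$. For a small fixed $\varepsilon$,
$$\operatorname{Lip}(\log q')\le B'/(1-\varepsilon e^{B'})\le B.$$
Toss an independent coin with probability $\varepsilon$ of heads. Continue with the law $\mu_o$ on heads, and with $q'\mu_o$ on tails.

This procedure does not change the law of the path. The heads cut the path into i.i.d. words, and (4.1) holds. Every allowed edge always has conditional probability at least some $c>0$, which gives the remaining claims. ∎

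Let $\nu$ be the law of $\psi(W_1)$. It has an exponential moment, and it has full support by (T). The law of large numbers and Birkhoff's theorem give $\nu(\alpha)=\mathbb E|W_1|\,\mu(\alpha\circ\psi)$. So $\nu$ is centered exactly when $\mu$ is.

For the rest of this section, $\mu$ corresponds to $m_*$.

### 4.2. The upper bound

Consider the closed words $w$ with trivial label and $\ell(w)\in(T-1,T]$. Attach fixed connecting words with trivial labels so that they are based at $o$. This map is bounded-to-one, and it changes $\mu[w]$ by a bounded factor. By (2.3), (4.1) and Proposition 3.1(a), the number of such words is at most
$$Ce^{hT}\sum_{k\le CT}\mathbb P\big(\psi(W_1\cdots W_k)=1,\ |W_1\cdots W_k|\ge cT\big)\le CTe^{hT-cI(T)}.$$
Here the terms with $k\le c'T$ are exponentially small if $c'$ is small.

A primitive word in this range has at least $cT$ distinct rotations, which cancels the factor $T$. Sum over unit intervals and use (2.4). This gives $N(T)\le Ce^{hT-cI(T)}$, and the constant $C$ is absorbed because $I(T)\to\infty$.

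### 4.3. The lower bound

If $G$ is not amenable, then $I(T)\ge cT$, and the bound $N(T)\ge1$ suffices. So assume that $G$ is amenable and put $I=I(T)$. Then $c\log T\le I=o(T)$. Proposition 3.1(b) supplies many closed words, and we must arrange that their periods lie within a bounded distance of $T$.

*Concentration.* Bounded distortion gives $|\ell(ww')-\ell(w)-\ell(w')|\le C_0$ for closed words at $o$. Put $L_n=\ell(W_1\cdots W_n)$. The means $\mathbb EL_n$ are comparable to $n$ and have bounded increments. The $i$th Doob martingale difference of $L_n$ is bounded by $C|W_i|$. The exponential tail therefore gives
$$\mathbb P(|L_n-\mathbb EL_n|>y)\le2e^{-cy^2/n}\qquad(0\le y\le n).\tag{4.2}$$

Choose an integer $t\asymp T$ with $|\mathbb EL_t-T|\le C$. Put $y=K\sqrt{TI}=o(T)$, where $K$ is a large constant. By Proposition 3.1(b) and the Poisson tail bound, some $n$ with $|n-t|\le y$ satisfies $\nu^{*n}(1)\ge e^{-C_1I}$. The constant $C_1$ does not depend on $K$.

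*Adjusting the period.* Fix closed words $u,v$ at $o$ with trivial labels and $\ell(v)-\ell(u)\ge4C_0+1$. Replacing a block $u$ by $v$ preserves the label. It increases $L_n$ by an amount in a fixed interval $[1,C_2]$.

Let $J=\{i\le n:W_i\in\{u,v\}\}$, and order $J$ uniformly at random. Let $\mathcal F$ consist of $J$, its ordering, and the blocks outside $J$. Given $\mathcal F$, we may generate the remaining blocks by drawing $k_0\sim\operatorname{Bin}(|J|,q)$ and placing $v$ in the first $k_0$ positions of $J$. Here $q=\mathbb P(W_1=v\mid W_1\in\{u,v\})$.

Consider the event
$$\psi(W_1\cdots W_n)=1,\qquad|J|\ge cn,\qquad\big|k_0-q|J|\big|\le y,\qquad|L_n-\mathbb EL_n|\le y.$$
By (4.2) and Hoeffding's inequality, it has probability at least $\frac12e^{-C_1I}$ if $c$ is small and $K$ is large. On this event $|L_n-T|\le Cy$.

Fix a value of $\mathcal F$ compatible with the event. The label is then trivial for every value of $k_0$, and $L_n$ increases with $k_0$ in steps belonging to $[1,C_2]$. Since $y=o(n)$, there is $k$ with $|k-q|J||\le Cy$ such that $k_0=k$ gives $L_n\in[T-C_2,T]$. This value has conditional probability at least
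$$(n+1)^{-1}e^{-Cy^2/n}\ge e^{-CI}.$$
Consequently,
$$\mathbb P\big(\psi(W_1\cdots W_n)=1,\ L_n\in[T-C_2,T]\big)\ge e^{-CI}.$$

By (4.1) and (2.3), there are at least $e^{hT-CI}$ closed words with trivial label and $\ell\le T$. Each has at most $CT$ rotations. Discarding proper powers and applying (2.4) proves Theorem A. ∎

## 5. An energy inequality

In this section $G$ and the Gibbs measure $\mu$ are arbitrary, and (T) and (N) hold.

Consider the lazy Markov chain on $\Sigma$ that stays at $x$ with probability $\frac12$ and moves to $ex$ with probability $\frac12\pi(e|x)$. The measure $\mu$ is stationary. After $n$ steps the chain is at $X_n=w_nx$, where $w_n$ is the word added so far. Put $Z_n=\psi(w_n)$ and $R_n=r(w_n|x)$.

Let $(U_av)(g)=v(ag)$. For Lipschitz $F:\Sigma\to\ell^2(G)$ and $s\in\mathbb R$, define
$$P_sF(x)=\sum_e\pi(e|x)e^{isr(ex)}U_{\psi(e)}F(ex),\qquad Q_s=\tfrac12(\mathrm{Id}+P_s).$$
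Then $Q_s^nF(x)=\mathbb E_x[e^{isR_n}U_{Z_n}F(X_n)]$. Write $\|F\|_2$ and $\|F\|_\infty$ for the $L^2(\mu)$ and supremum norms of $x\mapsto\|F(x)\|$.

Let $S'$ consist of $S$, the identity and all edge labels. Put
$$\operatorname{osc}F=\sup_{x,y\in\Sigma,\ a\in S'}\|U_aF(y)-F(x)\|,\qquad O_s(F)=\operatorname{osc}F+|s|\,\|F\|_\infty.$$

**Proposition 5.1.** *Fix $s_0>0$. There are quadratic forms $\mathcal W_s$ such that, uniformly for $|s|\le s_0$,*
$$\mathcal W_s(F)\asymp\|F\|_\infty^2+(\operatorname{Lip}F)^2,\qquad\mathcal W_s(F)-\mathcal W_s(Q_sF)\ge c\big(O_s(F)^2+(\operatorname{Lip}F)^2\big).$$

*Proof.* For admissible $wx$ put $A_w(x)=e^{isr(w|x)}U_{\psi(w)}F(wx)-F(x)$. Define
$$\omega_L=\max_{|w|\le L}\sup_x\|A_w(x)\|,\qquad\mathcal D_L=\|F\|_2^2-\|Q_s^LF\|_2^2.$$

*Step 1: for each $\varepsilon>0$ there are $L,C$ with $O_s(F)\le\varepsilon\operatorname{Lip}F+C\omega_L$.*

Fix $k$. Given $x,y$ and $a\in S'$, condition (T) provides a word $w$ with $\psi(w)=a$ and $d(wx,y)\le\theta^k$. Its length is bounded in terms of $k$. So for $L$ large,
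$$\|e^{isr(w|x)}U_aF(y)-F(x)\|\le\omega_L+\theta^k\operatorname{Lip}F.$$
It follows that
$$\operatorname{osc}F\le\omega_L+\theta^k\operatorname{Lip}F+C_k|s|\,\|F\|_\infty,\tag{5.1}$$
and that $\|F\|_\infty\le\|F(x)\|+\omega_L+\theta^k\operatorname{Lip}F$ for every $x$.

By (N) and compactness, there are finitely many closed words $w_j$ with trivial label such that $\max_j|e^{is\ell(w_j)}-1|\ge c|s|$ for $|s|\le s_0$. At the point $x=w_j^\infty$ we have $A_{w_j}(x)=(e^{is\ell(w_j)}-1)F(x)$. Hence, for any $k'$ and all sufficiently large $L$,
$$|s|\,\|F\|_\infty\le C\omega_L+s_0\theta^{k'}\operatorname{Lip}F.$$
Insert this in (5.1), choosing first $k$ and then $k'$ large.

*Step 2: for each $\varepsilon>0$ there are $L,C$ with*
$$O_s(F)\le\varepsilon\operatorname{Lip}F+C\mathcal D_L^{1/2}.\tag{5.2}$$

By stationarity, $\mathcal D_L$ is the $\mu$-average of the variance of $e^{isR_L}U_{Z_L}F(X_L)$ under $\mathbb P_x$. Every admissible word of length at most $L$, including the empty word, equals $w_L$ with probability at least $c_L>0$. So each $A_w$ with $|w|\le L$ has $L^2(\mu)$ norm at most $C_L\mathcal D_L^{1/2}$ on its domain.

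The Lipschitz constant of $A_w$ is at most $C(\operatorname{Lip}F+|s|\|F\|_\infty)$. Averaging over cylinders of length $j$ gives
$$\omega_L\le C\theta^j\big(\operatorname{Lip}F+O_s(F)\big)+C_{L,j}\mathcal D_L^{1/2}.$$
Substitute this into Step 1 and take $j$ large. This proves (5.2).

*Step 3: contraction of the Lipschitz constant.* We claim that
$$\operatorname{Lip}(P_sF)\le\theta\operatorname{Lip}F+CO_s(F).\tag{5.3}$$
For $x_0\ne y_0$, use $\|P_sF-F\|_\infty\le CO_s(F)$ and $\|F(x)-F(y)\|\le\operatorname{osc}F$. For $x_0=y_0$, write
$$\begin{aligned}P_sF(x)-P_sF(y)={}&\sum_e\pi(e|x)e^{isr(ex)}U_{\psi(e)}\big(F(ex)-F(ey)\big)\\&+\sum_e\pi(e|x)\big(e^{isr(ex)}-e^{isr(ey)}\big)U_{\psi(e)}F(ey)\\&+\sum_e\big(\pi(e|x)-\pi(e|y)\big)\big(e^{isr(ey)}U_{\psi(e)}F(ey)-F(y)\big).\end{aligned}$$
The first sum has norm at most $\theta\operatorname{Lip}F\,d(x,y)$. The other two have norm at most $CO_s(F)\,d(x,y)$. This proves (5.3).

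Combine (5.2), for a small $\varepsilon$, with (5.3). For some $L$ and some $\lambda<1$ we get
$$(\operatorname{Lip}Q_sF)^2\le\lambda(\operatorname{Lip}F)^2+C\mathcal D_L.$$
Now set
$$\mathcal W_s(F)=\sum_{j=0}^{L-1}\|Q_s^jF\|_2^2+\eta(\operatorname{Lip}F)^2.$$
For small $\eta>0$ we have $\mathcal W_s(F)-\mathcal W_s(Q_sF)\ge c(\mathcal D_L+(\operatorname{Lip}F)^2)$, and (5.2) gives the stated inequality. The norm equivalence holds because $Q_s$ contracts $\|\cdot\|_2$ and $\|F\|_\infty\le\|F\|_2+\operatorname{Lip}F$. ∎

## 6. A renewal theorem for virtually nilpotent groups

Assume that $G$ is virtually nilpotent of growth degree $D$, that $\mu$ is centered, and that (T) and (N) hold.

**Theorem 6.1.** *There is $\kappa\in(0,\infty)$ with the following property. Let $u\ge0$ be Lipschitz on $\Sigma$, and let $\chi$ be either in $C_c(\mathbb R)$ or the indicator of a bounded interval. For all $g\in G$ and $x\in\Sigma$, as $T\to\infty$,*
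$$T^{D/2}\sum_{\psi(w)=g}\pi(w|x)\,u(wx)\,\chi(r(w|x)-T)\longrightarrow\frac\kappa{\bar r}\,\mu(u)\int\chi.$$
*The left side is bounded uniformly in $x$ and $T\ge1$.*

### 6.1. Decay and equicontinuity

Put $K_n^s[u](x,g)=\mathbb E_x[u(X_n)e^{isR_n};Z_n=g]$.

**Lemma 6.2.** *For fixed $u$ and $s_0$ there is $\alpha>0$ such that, for $|s|\le s_0$ and all $x,g,a$ and $n\ge1$,*
$$|K_n^s[u](x,g)|\le Cn^{-D/2}e^{-cs^2n},$$
$$|K_n^s[u](x,ga)-K_n^s[u](x,g)|\le Cn^{-D/2}e^{-cs^2n}(|a|/\sqrt n)^\alpha.$$

*Proof.* We may assume that $n\ge3$. First suppose $\|u\|_\infty+\operatorname{Lip}u\le1$, and put $F_n=Q_s^n(u\delta_1)$. Then $F_n(x)(g)=K_n^s[u](x,g^{-1})$, and $F_n(x)$ has $\ell^1$ norm at most $1$. By (2.2) and Proposition 5.1, the bounded decreasing sequence $z_n=\mathcal W_s(F_n)$ satisfies
$$z_n-z_{n+1}\ge c\big(z_n^{1+2/D}+s^2z_n+(\operatorname{osc}F_n)^2\big).$$
Hence $z_n\le Cn^{-D/2}e^{-cs^2n}$. Telescoping, we obtain
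$$\|F_n\|_\infty\le Cn^{-D/4}e^{-cs^2n},\qquad\frac1n\sum_{n/3\le k\le2n/3}\operatorname{osc}F_k\le Cn^{-D/4-1/2}.\tag{6.1}$$

To pass to pointwise bounds, we adapt an argument of Hebisch and Saloff-Coste [HS]. Fix $j\ge1$, and choose a point $y_v$ in each cylinder $[v]$ of length $j$. For $n/3\le k\le2n/3$ we claim that
$$K_n^s[u](x,\cdot)=\sum_{|v|=j}K_{n-k}^s[u](y_v,\cdot)*K_k^s[1_{[v]}](x,\cdot)+O(\theta^jn^{-D/2}),\tag{6.2}$$
uniformly on $G$.

To see this, apply the Markov property at time $k$, and replace $X_k\in[v]$ by $y_v$. By bounded distortion, this changes $K_{n-k}^s[u](X_k,g')$ by at most $C\theta^j\sum_yK_{n-k}^0[1](y,g')$, where $y$ runs over one reference point for each vertex. Cauchy–Schwarz and (6.1) then bound the total error as claimed.

There are exponentially many words $v$, and $\operatorname{Lip}1_{[v]}\le\theta^{-j}$. So (6.1), (6.2) and Cauchy–Schwarz give, for a constant $B>1$,
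$$|K_n^s[u](x,g)|\le Cn^{-D/2}\big(\theta^j+B^je^{-cs^2n}\big).$$
Right differences act on the second convolution factor in (6.2). Averaging over $k$ therefore gives
$$|K_n^s[u](x,ga)-K_n^s[u](x,g)|\le Cn^{-D/2}\big(\theta^j+B^j|a|/\sqrt n\big).$$
There is $\alpha'>0$ such that $\inf_{j\ge1}(\theta^j+B^j\eta)\le C\eta^{\alpha'}$ for $\eta\le1$. Optimizing $j$ proves the first assertion. The second follows by taking the geometric mean of the two optimized bounds when $|a|\le\sqrt n$, and from the first assertion otherwise. ∎

Call $\chi$ *band-limited* if it is continuous and integrable and its Fourier transform has compact support. For such $\chi$ put
$$k_n(g,t)=n^{(D+1)/2}\,\mathbb E_x[u(X_n)\chi(R_n-t);Z_n=g].$$
Fourier inversion and Lemma 6.2 give
$$|k_n|\le C,\qquad|k_n(ga,t')-k_n(g,t)|\le C(|a|/\sqrt n)^\alpha+C|t-t'|/\sqrt n.\tag{6.3}$$
Taking a band-limited majorant of $1_{[0,1]}$, we also get, uniformly in $x,g,t$,
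$$\mathbb P_x(Z_n=g,\ R_n\in[t,t+1])\le Cn^{-(D+1)/2}.\tag{6.4}$$

### 6.2. The diffusion limit

Choose a torsion-free nilpotent subgroup $H$ of finite index, and a set $\mathcal C\ni1$ of representatives for $G/H$. By Malcev's theorem, $H$ is a lattice in a simply connected nilpotent Lie group. Identify that group with its Lie algebra $\mathfrak n$.

Put $\mathfrak g=\mathfrak n\oplus\mathbb R$. Choose a splitting $\mathfrak g=\bigoplus\mathfrak m_i$ adapted to the lower central series, with $\mathbb R\subset\mathfrak m_1$. Let $\Lambda_\varepsilon$ act on $\mathfrak m_i$ as multiplication by $\varepsilon^i$. The product
$$y*_\varepsilon z=\Lambda_\varepsilon(\Lambda_\varepsilon^{-1}y\cdot\Lambda_\varepsilon^{-1}z)$$
is polynomial in $(\varepsilon,y,z)$. At $\varepsilon=0$ it defines the associated graded group, whose Lie algebra is generated by $\mathfrak m_1$.

Write $g=c(g)\gamma(g)$ with $c(g)\in\mathcal C$ and $\gamma(g)\in H$. Put $\rho=\bar r/2$ and
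$$y_n(g,t)=\Lambda_{1/\sqrt n}\big(\log\gamma(g),\ t-n\rho\big).$$
Tiling by a fundamental domain for $H$ shows that the image of $n^{-(D+1)/2}(\text{counting}\times dt)$ under $y_n$ converges vaguely to a Lebesgue measure $dy$ on $\mathfrak g$. We also use Guivarc'h's estimate [Gu]:
$$|g|\le C\Big(1+\max_i\|(\log\gamma(g))_i\|^{1/i}\Big).\tag{6.5}$$

**Lemma 6.3.** *There is a smooth probability density $q$ on $\mathfrak g$, with $q(0)>0$, such that for all $x$, all Lipschitz $u$ and all $\Phi\in C_c(\mathfrak g)$,*
$$\mathbb E_x[u(X_n)\Phi(y_n(Z_n,R_n))]\to\mu(u)\int\Phi q\,dy.$$

*Proof.* The process $\hat X_n=(X_n,c(Z_n))$ is the lazy chain of a finite covering graph, which is strongly connected by (T). Its stationary measure is $\hat\mu=\mu\times\text{uniform}$. Its transition operator $Q$ has a spectral gap on Lipschitz functions, by the Ruelle–Perron–Frobenius theorem and laziness.

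Each step multiplies $(\log\gamma(Z_n),R_n-n\rho)$ on the left by a bounded increment $b=\sum b_i$, with $b_i\in\mathfrak m_i$. For any homomorphism $\alpha:H\to\mathbb R$, the transfer $g\mapsto\sum_{c\in\mathcal C}\alpha(\gamma(gc))$ is a homomorphism on $G$. Since $\mu$ is centered, $b_1$ therefore has stationary mean zero. So there is a Lipschitz $\mathfrak m_1$-valued function $\zeta$ with $(\mathrm{Id}-Q)\zeta(\hat x)=\mathbb E_{\hat x}b_1$.

We use the perturbed test function method. Put $V_b^\varepsilon\Phi(y)=\frac d{dt}\Phi((tb)*_\varepsilon y)|_{t=0}$, and define
$$\mathcal A_{\hat x}=\mathbb E_{\hat x}\big[V_{b_2}^0+\tfrac12(V_{b_1}^0)^2+V_{b_1}^0V_{\zeta(\hat X_1)}^0\big],\qquad\mathcal A=\int\mathcal A_{\hat x}\,d\hat\mu.$$
These operators lie in a finite-dimensional space, so we can also solve $(\mathrm{Id}-Q)\mathcal B_{\hat x}=\mathcal A_{\hat x}-\mathcal A$. For $\Phi\in C_c^\infty(\mathfrak g)$ put
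$$\Phi_\varepsilon(\hat x,\cdot)=\Phi+\varepsilon V^\varepsilon_{\zeta(\hat x)}\Phi+\varepsilon^2\mathcal B_{\hat x}\Phi.$$
Taylor's formula gives, uniformly in $(\hat x,y)$,
$$\mathbb E_{\hat x}\Phi_\varepsilon(\hat X_1,\Lambda_\varepsilon b*_\varepsilon y)-\Phi_\varepsilon(\hat x,y)=\varepsilon^2\mathcal A\Phi(y)+O(\varepsilon^3).\tag{6.6}$$

The symmetric second-order part of $\mathcal A$ is given by half the covariance of the martingale difference $b_1+\zeta(\hat X_1)-\zeta(\hat X_0)$. The remaining part is an invariant vector field from $\mathfrak m_2$. Thus $\mathcal A$ generates an invariant diffusion on $(\mathfrak g,*_0)$, with laws $\lambda_t$, and $C_c^\infty$ is a core for its generator.

The Trotter–Kurtz theorem [EK, Theorem 1.6.5] says that convergence on a core, in the sense of (6.6), implies convergence of the semigroups. Taking $\varepsilon=n^{-1/2}$ gives $\mathbb E_x\Phi(y_n(Z_n,R_n))\to\lambda_1(\Phi)$. To insert $u$, omit the last $j$ increments from the argument of $\Phi$. This costs $o(1)$ for fixed $j$, and $Q^ju\to\mu(u)$ uniformly as $j\to\infty$.

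By (6.4), $\lambda_1$ is absolutely continuous. Its Gaussian projection to $\mathfrak m_1$ is therefore nondegenerate, so the diffusion fields generate the graded Lie algebra. Hörmander's theorem gives smooth densities $q_t$. The Stroock–Varadhan support theorem and Chow's theorem show that each $\lambda_t$ has full support. Hence $\{q_{1/2}>0\}$ is open and dense, and
$$q_1(0)\ge\int q_{1/2}(y)q_{1/2}(y^{-1})\,dy>0.$$
Take $q=q_1$. ∎

### 6.3. Proof of Theorem 6.1

*The local limit theorem.* Let $\chi$ be band-limited, fix $g$, and let $\tau_n\to\tau$. Choose a continuous $\Phi\ge0$ of integral $1$, supported in $(0,\tau)+\Lambda_\eta(\text{unit ball})$. By Lemma 6.3 and dominated convergence,
$$\begin{aligned}n^{-(D+1)/2}\sum_{g'}\int\Phi(y_n(g',t))k_n(g',t)\,dt&=\int\chi(v)\,\mathbb E_x[u(X_n)\Phi(y_n(Z_n,R_n-v))]\,dv\\&\to\mu(u)\int\chi\int\Phi q.\end{aligned}$$
By (6.3) and (6.5), the left side equals $k_n(g,n\rho+\tau_n\sqrt n)+O(\eta^\alpha)+o(1)$. Letting $\eta\to0$ shows that
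$$k_n(g,n\rho+\tau_n\sqrt n)\to\mu(u)\,q(0,\tau)\int\chi.$$
The indicator of a bounded interval $J$ lies between band-limited functions whose integrals are arbitrarily close (Beurling–Selberg). So, locally uniformly in $\tau$,
$$n^{(D+1)/2}\,\mathbb E_x[u(X_n);Z_n=g,\ R_n\in n\rho+\tau\sqrt n+J]\to\mu(u)\,|J|\,q(0,\tau).\tag{6.7}$$

*Tails.* We claim that, uniformly in $x,g,n,T$,
$$\mathbb P_x(Z_n=g,\ R_n\in T+J)\le Cn^{-(D+1)/2}e^{-c(T-n\rho)^2/n}.\tag{6.8}$$
Split the trajectory into two halves. On this event, the roof sum over one half deviates from its stationary mean by at least $|T-n\rho|/2-C$.

The function $\zeta$ writes $R_k-k\rho$ as a martingale with bounded increments plus a bounded term. So Azuma's inequality bounds the probability of the deviating half by the Gaussian factor in (6.8). Once that half is fixed, the other half has a prescribed label and a roof sum in a prescribed bounded interval, and (6.4) applies to it.

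The two bounds may be multiplied. Indeed, by bounded distortion we may start the second half from a reference point at the junction vertex. This changes probabilities by a bounded factor and roof sums by a bounded amount. This proves (6.8).

*Summation.* The lazy chain spends an expected time $2$ at each word that it visits. Hence for $\chi=1_J$ the sum in Theorem 6.1 equals
$$\tfrac12\sum_n\mathbb E_x[u(X_n);Z_n=g,\ R_n\in T+J].$$
Put $\tau_n=(T-n\rho)/\sqrt n$. By (6.8), the terms with $|\tau_n|>K$ contribute at most $Ce^{-cK^2}T^{-D/2}+Ce^{-cT}$. For the other terms $n\sim T/\rho$, and consecutive values of $\tau_n$ differ by $(1+o(1))\rho/\sqrt n$. So (6.7) gives a Riemann sum, and the theorem follows with
$$\kappa=\rho^{D/2}\int_{\mathbb R}q(0,\tau)\,d\tau.$$
This constant is positive by Lemma 6.3 and finite by (6.8). The uniform bound also follows from (6.8). Approximation by step functions gives the case $\chi\in C_c(\mathbb R)$. ∎

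## 7. Proof of Theorem B

*Local mixing.* Let $\Sigma^\pm$ be the two-sided shift. The lifted suspension is the quotient of $\Sigma^\pm\times G\times\mathbb R$ by the map
$$\Theta(x,g,t)=(\sigma x,\ g\psi(x_0),\ t-r(x)).$$
Its measure is induced by $\bar r^{-1}\mu\times\text{counting}\times dt$. A function in $C_c(X)$ pulls back to the $\Theta$-periodization of a compactly supported continuous function.

First let $A,B$ be the periodizations of $u_i(x)\delta_{g_i}(g)\chi_i(t)$ for $i=1,2$, where $u_i\ge0$ is Lipschitz and one-sided and $\chi_i\in C_c(\mathbb R)$. For large $T$, unfolding shows that their correlation equals
$$\frac1{\bar r}\int u_2(x)\sum_{\psi(w)=g_1^{-1}g_2}\pi(w|x)\,u_1(wx)\,\chi(r(w|x)-T)\,d\mu(x),$$
where $\chi(v)=\int\chi_1(t)\chi_2(t-v)\,dt$. Theorem 6.1 and dominated convergence give the required limit.

Linearity and uniform approximation on a common compact support extend the limit to all one-sided functions. Composing with a power of $\Theta$ does not change a periodization. So the limit holds for functions that depend on finitely many past coordinates. A second uniform approximation gives the general case.

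*Closed orbits.* Let $\mu$ correspond to $m_*$. We follow Lalley's method [L2]. For each word $v$ of length $j$, choose $x_v\in[v]$. A word $w$ beginning with $v$ is closed exactly when $wx_v$ is admissible. In that case the sums of $f$ and $r$ along $wx_v$ and along $w^\infty$ differ by $O(\theta^j)$.

Apply Theorem 6.1 with $x=x_v$ and $u=r1_{[v]}$. Sum over $v$ and over $g\in\mathfrak c$, and then let $j\to\infty$. For every bounded interval $J$, (2.3) gives
$$\sum_{\substack{w\text{ closed},\ \psi(w)\in\mathfrak c\\ \ell(w)\in T+J}}r(w^\infty)\,e^{\xi(\mathfrak c)-h\ell(w)}\sim|\mathfrak c|\,\kappa\,|J|\,T^{-D/2}.$$
Proper powers contribute an exponentially small amount. The rotations of a primitive word $w$ have conjugate labels, and their values $r(w^\infty)$ add up to $\ell(w)$. So the number of primitive cyclic words with label in $\mathfrak c$ and period in $(T,T+\eta]$ is
$$(1+O(\eta)+o(1))\,|\mathfrak c|\,e^{-\xi(\mathfrak c)}\,\kappa\,\eta\,e^{hT}\,T^{-1-D/2}.$$
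Sum over such intervals, let $\eta\to0$, and apply (2.4). ∎

## 8. Proof of Theorem C and its consequences

Let $\mu$ correspond to $m$, and let $\nu$ be as in §4.1. By (4.1), the sum
$$\Xi=\sum_{w\text{ closed at }o,\ \psi(w)=1}\mu_o[w]$$
diverges exactly when the $\nu$-walk is recurrent.

If $\Xi<\infty$, the Borel–Cantelli lemma shows that almost every point of $\Sigma_o\times\{1\}$ returns there only finitely often. So neither the skew product nor the flow is conservative. The flow is not ergodic either, because an ergodic flow whose orbits are null sets is conservative.

If $\Xi=\infty$, the irreducible $\nu$-walk visits every element of $G$ infinitely often. Almost every point of $\Sigma\times G$ enters $\Sigma_o\times G$, and therefore visits $\Sigma_o\times\{1\}$ infinitely often. The first-return map to this set has full branches and bounded distortion, so it is ergodic. Hence the skew product is conservative and ergodic. These properties pass to its natural extension and to the suspension.

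It remains to show that $\Xi=\infty$ is equivalent to condition 3.

Suppose the $\nu$-walk is recurrent. It is centered by the law of large numbers. Varopoulos's theorem says that a finitely generated group carrying an irreducible recurrent walk is virtually $\mathbb Z^d$ with $d\le2$ [Wo, Theorem 3.24]. So condition 3 holds.

Conversely, assume condition 3. The sum $\Xi$ does not involve the roof, so we may choose a roof that satisfies (N). Take a closed word $w_1$ with trivial label. Since $G$ is infinite, the graph is not a single cycle, so some word $v$ does not occur in $w_1^\infty$. By (T), $v$ extends to a closed word $w_2$ with trivial label. For $r=1+\sqrt2\,1_{[v]}$ the ratio $\ell(w_2)/\ell(w_1)$ is irrational, so (N) holds.

Now apply Theorem 6.1 with $x\in\Sigma_o$, $u=1_{\Sigma_o}$ and $g=1$. It gives $\Xi\ge c\sum_{T\ge T_0}T^{-D/2}$, summed over integers $T$. This diverges because $D\le2$. ∎

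The proof used only (T), so it applies to every irreducible group extension of a subshift of finite type.

**Corollary 8.1 (Jaerisch's conjecture [Ja, §1.4]).** *Consider an irreducible $G$-extension of a subshift of finite type. If the lift of a Hölder potential is recurrent in Sarig's sense, then $G$ is virtually $\mathbb Z^d$ with $d\le2$.*

*Proof.* We may assume that $G$ is infinite. Pass to a power of the skew product and restrict to a cyclic class. This replaces $G$ by a subgroup of finite index and makes the extension mixing. By [Ja, Theorem 1.1], recurrence then implies that the product of a Gibbs measure on the base with counting measure is conservative. Thus $\Xi=\infty$, and the argument above applies. ∎

**Corollary 8.2.** *Let $\Gamma$ be the fundamental group of a closed manifold of variable negative curvature. A normal subgroup $\Gamma'\ne1$ is of divergence type if and only if $\Gamma/\Gamma'$ is virtually $\mathbb Z^d$ with $d\le2$.*

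*Proof.* The finite-index case is classical. A nontrivial normal subgroup of divergence type has the same critical exponent $\delta$ as $\Gamma$ [MYJ]. So $\Gamma'$ is of divergence type exactly when its Poincaré series diverges at $\delta$. By the Hopf–Tsuji–Sullivan theorem [Ro], this is equivalent to conservativity of the lifted Bowen–Margulis measure. That measure is centered by flip symmetry, so Theorem C applies. ∎
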